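# Relative equilibria of black holes: helically symmetric binaries in general relativity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact solutions of the Einstein vacuum equations, with zero cosmological constant, in which two or more black holes rotate rigidly around each other for all time. The masses are arbitrary and the angular velocity is small. The spacetimes have a helical Killing field which generates all the horizons. They extend smoothly through the light cylinder, where the equations change type, to any prescribed number of wavelengths. A finite dimensional reduction places the black holes near a relative equilibrium of the Newtonian $N$-body problem.

**Mathematics Subject Classification (2020).** Primary: 83C57; Secondary: 35B25, 35M30, 35Q76, 70F10.

## 1. Introduction and statement of the main results

We study the Einstein vacuum equations
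$$\mathrm{Ric}(g)=0\tag{1}$$
for a Lorentzian metric in four dimensions, in units $G=c=1$. In Newton's theory two bodies can circle each other forever. In Einstein's theory they radiate, and a circular orbit can last only if incoming waves make up for the loss. Blackburn and Detweiler [BD] proposed to look for solutions of this kind. Such a solution has a *helical* Killing field, which combines a time translation with a rotation. Helical binaries underlie the first law of binary black hole mechanics [FUS] and the numerical computation of quasi-circular orbits [GGB]. To our knowledge their existence has remained open, even in a bounded region containing the two bodies.

We first recall the Newtonian picture. Write $x=(x',x^3)\in\mathbb R^2\times\mathbb R$. Masses $m_1,\dots,m_N$ placed at the points $\xi_j=\omega^{-2/3}(\zeta_j,0)$ rotate rigidly about the $x^3$-axis, with angular velocity $\omega$, exactly when $\zeta\in(\mathbb R^2)^N$ is a critical point of
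$$\mathcal V_m(\zeta)=\sum_{i<j}\frac{m_im_j}{|\zeta_i-\zeta_j|}+\frac12\sum_j m_j|\zeta_j|^2 .$$
These are the *relative equilibria*. For any masses there is exactly one whose points lie on the $x^1$-axis in the order $1,\dots,N$, the *Euler–Moulton configuration*.

In the rotating frame the Minkowski metric is
$$\eta_\omega=-dt^2+|dx+\omega Jx\,dt|^2,\qquad Jx=(-x^2,x^1,0).$$
Its helical Killing field is $K=\partial_t$. This field is timelike inside the *light cylinder* $|x'|=1/\omega$ and spacelike outside. Accordingly, (1) is of mixed elliptic–hyperbolic type on $K$-invariant metrics. A single black hole is described by the Schwarzschild metric
$$g_m=-V^2dt^2+\Big(1+\frac m{2r}\Big)^4|dx|^2,\qquad V=\frac{2r-m}{2r+m},\qquad r=|x|>\frac m2 .$$

**Theorem 1.** *Let $N\ge2$ and $m_1,\dots,m_N>0$, and let $\bar\zeta$ be the Euler–Moulton configuration. For every $R>1$ there is $C>0$ such that, for all sufficiently small $\omega>0$, there exist points*
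$$\xi_j=\omega^{-2/3}(\zeta_j^\omega,0),\qquad|\zeta^\omega-\bar\zeta|\le C\omega^{2/9},$$
*and a smooth Lorentzian solution $g$ of (1) on $\mathbb R\times\Omega$, where*
$$\Omega=\{x:\ |x|<R/\omega,\ |x-\xi_j|>m_j/2\text{ for all }j\},$$
*with the following properties.*

*(i) $K=\partial_t$ is a Killing field. Every Killing field which commutes with $K$ is a constant multiple of $K$.*

*(ii) Each sphere $|x-\xi_j|=m_j/2$ is the bifurcation sphere of a Killing horizon of $K$, with surface gravity $1/(4m_j)$, across which $g$ extends analytically as a solution of (1). As $\omega\to0$, $g(\cdot+\xi_j)$ converges to $g_{m_j}$ uniformly on bounded sets.*

*(iii) With $\rho(x)=\min_j|x-\xi_j|$, we have $|\partial^i(g-\eta_\omega)|\le C\rho^{-1-i}$ on $\Omega$ for $i=0,1,2$. The field $K$ is null on a smooth hypersurface $|x'|=1/\omega+O(1)$, timelike inside it and spacelike outside it.*

For $N=2$ this is a binary of arbitrary mass ratio, and it obeys Kepler's law $\omega^2|\xi_1-\xi_2|^3\to m_1+m_2$. By (i), it is not a stationary axisymmetric spacetime written in rotating coordinates. The metric is invariant under $(t,x^2)\mapsto(-t,-x^2)$, which exchanges incoming and outgoing waves.

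The number $R$ is arbitrary but finite, and we claim nothing at infinity. Asymptotic flatness is not expected there, since time-periodic, asymptotically flat vacuum spacetimes are stationary near infinity [GS, AS]. We bound the waves by (iii), but we do not compute their amplitude.

The black holes need not be aligned.

**Theorem 2.** *Let all the masses be equal, and let $\bar\zeta$ be the relative equilibrium formed by the vertices of a regular $N$-gon. Then the conclusions of Theorem 1 hold for $\bar\zeta$.*

Both results are cases of a general statement. Let $\Gamma\subset O(2)$ be a finite group which also acts on $\{1,\dots,N\}$ by permutations preserving the masses. Set
$$\mathcal C_\Gamma=\{\zeta\in(\mathbb R^2)^N:\ \zeta_{\gamma j}=\gamma\zeta_j\text{ for all }\gamma\in\Gamma\text{ and all }j\}.$$

**Theorem 3.** *Let $N\ge2$, and let $\bar\zeta$ be a non-degenerate critical point of the restriction of $\mathcal V_m$ to $\mathcal C_\Gamma$. Then the conclusions of Theorem 1 hold for $\bar\zeta$.*

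This covers every relative equilibrium which has an axis of symmetry in its plane and is non-degenerate up to rotations. Configurations with no such axis are not treated.

Section 2 describes the method and earlier work. Section 3 contains the analysis of one black hole and the ansatz. In Sections 4 and 5 we solve a projected problem in a ball inside the light cylinder, and in Section 6 we reduce (1) in that ball to finitely many equations. Section 7 continues the solution through the light cylinder. The theorems are proved in Section 8, with the help of a short appendix on $\mathcal V_m$.

## 2. The setup

Given a metric $g$, a 1-form $\alpha$ and a symmetric 2-tensor $h$, let $\delta_g^*\alpha$ be the symmetrized covariant derivative, and set
$$\check h=h-\tfrac12(\mathrm{tr}_gh)\,g,\qquad\beta_gh=-\mathrm{div}_g\check h .$$
With $\Delta_L$ the Lichnerowicz Laplacian, we have the standard identities
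$$\beta_g\mathrm{Ric}(g)=0,\qquad\mathrm{Ric}'_g\,h+\delta_g^*\beta_gh=\tfrac12\Delta_Lh,\qquad2\beta_g\delta^*_g\alpha=\nabla^*\nabla\alpha-\mathrm{Ric}(\alpha).\tag{2}$$
All tensors below are *stationary*, meaning that their components do not depend on $t$. Integrals are taken in $x$, with density $\sqrt{|\det g|}$. The flux of a vector field $W$ through a surface is $\oint W^in_i\sqrt{|\det g|}\,dS$, so that the divergence theorem holds.

To handle the horizons we substitute $t=-i\tau$. On stationary tensors this only multiplies components by powers of $i$, and it commutes with all the operations in (2). Real tensors become complex ones whose even part under $\tau\mapsto-\tau$ is real and whose odd part is imaginary. The metric $g_m$ becomes
$$V^2d\tau^2+\frac{16m^2\,dV^2}{(1-V^2)^4}+\frac{4m^2}{(1-V^2)^2}\,g_{S^2}.$$
In the coordinates
$$(a^1,a^2)=V\Big(\cos\frac{\tau}{4m},\ \sin\frac\tau{4m}\Big)\tag{3}$$
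this is an analytic Riemannian metric on the product of a disc and $S^2$. *Regularity of a tensor at a horizon always means regularity in the chart (3).* A horizon is thus an interior set for elliptic theory, and it gives no boundary terms. Different horizons have different periods in $\tau$. This is harmless, because nothing depends on $\tau$.

The construction has two stages. We first solve (1) in the ball $|x|\le r_0/\omega$, with $r_0$ small and fixed, where the problem is elliptic. The boundary conditions respect the decomposition in spherical harmonics. Since the black holes are very far from the boundary, the high harmonics of the solution are extremely small there. Its Cauchy data are therefore analytic with as large a radius as we wish, and a Cauchy–Kovalevskaya argument carries the solution out to $|x|=R/\omega$.

The first stage follows the idea of Campos, del Pino and Dolbeault [CDD], who built rotating solutions of the Vlasov–Poisson system. They superpose non-rotating cells at distances of order $\omega^{-2/3}$, solve modulo translations of the cells, and recover the Newtonian function $\mathcal V_m$ in the reduced problem. We compute the reduced equations by the surface integrals of Einstein, Infeld and Hoffmann [EIH] instead of an energy. Imaginary time at horizons goes back to [GH]. Imposing the gauge as a boundary condition is as in [An]. Section 7 uses exponential weights in the manner of Combes and Thomas [CT], and a norm of the kind used for abstract Cauchy–Kovalevskaya theorems, see [Ca].

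Helical solutions are known for point charges [Sc] and for point masses in scalar gravity on Minkowski space [BHS]. Torre [To] treated the linear helically reduced wave equation across the light cylinder. For (1), Klein [Kl] derived the reduced equations for binary black holes and studied formal expansions, and [A+] began a numerical program based on standing waves.

The closest rigorous results are of two kinds. Hintz [Hi] glues a small black hole along a timelike geodesic of a given spacetime, for a finite time and an extreme mass ratio. With a positive cosmological constant, static binaries were found numerically in [DGSW], and static axisymmetric solutions with several black holes have recently been constructed; see [Mc], [LR] and the work of Ozuch discussed in [LR]. There the black holes are held apart by the cosmological constant and the problem is elliptic throughout. Here they are held apart by their orbital motion, and the equations change type.

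## 3. Construction of relative equilibria

### 3.1. Some notations

Set $\varepsilon=\omega^{2/3}$ and $\xi_j=\varepsilon^{-1}(\zeta_j,0)$. For a large fixed $\mu$ we assume
$$|\zeta_j|\le\mu,\qquad|\zeta_i-\zeta_j|\ge10/\mu\quad(i\ne j).\tag{4}$$
We work in
$$M=\{|x|\le L,\ |x-\xi_j|\ge m_j/2\text{ for all }j\},\qquad L=r_0/\omega,$$
where $r_0<1$ will be fixed in Section 5. Until then, constants depend only on the masses and $\mu$. For a tensor field, $T=O(\varphi)$ includes the bounds $|\partial^iT|\le C\rho^{-i}\varphi$ for the derivatives that are used.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Set
$$\chi_j=\chi(\mu\varepsilon|x-\xi_j|),\qquad\theta=1-\sum_j\chi(|x-\xi_j|/m_j),$$
$$U_j=\frac{m_j}{|x-\xi_j|},\qquad U=\sum_jU_j,\qquad\mathsf e=dt^2+|dx|^2 .$$
Let $g_j$ be $g_{m_j}$ centred at $\xi_j$, so that $g_j=\eta_0+2U_j\mathsf e+O(U_j^2)$. Let $G$ denote the Einstein tensor. For any function $\varphi(x)$,
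$$\beta_{\eta_0}(\varphi\,\mathsf e)=0,\qquad G'_{\eta_0}(2\varphi\,\mathsf e)=-2\Delta\varphi\;dt^2 .\tag{5}$$

### 3.2. The basic cell problem

In this subsection $g_m$ is the Riemannian Schwarzschild metric. The functions $p_a=(1+m^2/(4r^2))\,x^a$, $a=1,2,3$, are harmonic for $g_m$. Hence $H_a=\nabla^2p_a$ is trace-free and divergence-free, and $\Delta_LH_a=0$. Moreover $H_a=O(r^{-2})$ and $\nabla p_a=\partial_a+O(r^{-1})$.

The $H_a$ represent translations of the black hole, and we need to know that there is no other kernel. This is a linearized uniqueness theorem, for which we claim no novelty. The proof adapts Robinson's argument [Ro], in the conformal variables of [BM].

**Lemma 1.** *(a) Let $Y$ be a bounded stationary vector field on $\{r>m/2\}$ with $\nabla^*\nabla Y=0$. If $Y\to0$ at infinity, then $Y=0$.*

*(b) Let $h$ be stationary and regular at the horizon, with $\Delta_Lh=0$ and $h=O(r^{-1/3})$. Then $h$ is a linear combination of $H_1,H_2,H_3$.*

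*Proof.* We may assume that the tensors are real in imaginary time.

(a) The function $\log V$ is harmonic. For $\delta>0$, the function $|Y|^2+\delta\log V$ is subharmonic. It tends to $-\infty$ at the horizon and to $0$ at infinity, so it is nonpositive. Let $\delta\to0$.

(b) The flat Laplacian of the components of $h$ is $O(r^{-10/3})$, so $h=O(r^{-1})$. By (2), $\nabla^*\nabla\beta h=0$. Thus $\beta h=0$ by (a), and $\mathrm{Ric}'h=0$. The odd and even parts of $h$ satisfy these equations separately. We show that each of them is a Lie derivative of $g_m$.

*The odd part.* Write it as $2V^2d\tau\,A$, where $A$ is a spatial 1-form. At a point of the horizon, a symmetric tensor invariant under rotations of $(a^1,a^2)$ is even. So the odd part vanishes there, and $|A|+V|\partial A|$ is bounded near the horizon.

The mixed components of $\mathrm{Ric}'h=0$ read $\mathrm{div}(V^3dA)=0$ in the spatial metric. Multiply by $A$ and integrate. The boundary terms vanish at both ends, so $dA=0$. Thus $A=d\varphi$ with $\varphi=O(\log r)$ at infinity, and the odd part is $\mathcal L_{\varphi\partial_\tau}g_m$.

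*The even part.* By scaling take $m=2$. To a static metric $V^2d\tau^2+\gamma_0$ associate
$$\gamma=\Big(\frac{1+V}2\Big)^4\gamma_0,\qquad\psi=\frac{1-V}{1+V},\qquad f=\psi^{-2},\qquad\lambda=\frac{|df|_\gamma^2}{2f}.$$
By the formulas for a conformal change, the vacuum equations become $R_\gamma=0$, $\Delta_\gamma\psi=0$ and
$$(1-\psi^2)\mathrm{Ric}_\gamma=-2\psi\nabla^2\psi+6\,d\psi^2-2|d\psi|^2\gamma .$$
In terms of $f$ they give
$$(f^2-f)\,\mathrm{Ric}_\gamma=\nabla^2f-\lambda\gamma,\qquad d\lambda=(f-1)\,\mathrm{Ric}_\gamma(\nabla f,\cdot),\tag{6}$$
where the second equation is the divergence of the first. For Schwarzschild, $\gamma$ is Euclidean on $\{r\ge1\}$, $f=r^2$ and $\lambda=2$.

Denote by dots the variations induced by $h$, and by $S$ the variation of $\mathrm{Ric}_\gamma$. They are smooth up to $r=1$, and $S$ is trace-free and divergence-free. By (6), $d\dot\lambda=2(r^2-1)S(x,\cdot)$. Hence
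$$\mathrm{div}\big((r^2-1)^{-1}\nabla\dot\lambda\big)=0 .$$
On the horizon $\lambda=128|dV|^2_{\gamma_0}$, and this value is fixed by regularity in the chart (3). So $\dot\lambda=0$ at $r=1$. Also $\dot\lambda$ is bounded, since $h=O(r^{-1})$. Comparison with the solutions $\pm\delta(r-1)^2/r$, followed by $\delta\to0$, gives $\dot\lambda=0$. Therefore $S(x,\cdot)=0$.

Put $Q=r^2(r^2-1)S$. Linearize the Ricci identity for $\nabla^3f$, use (6), and contract once with $x$. In dimension three the curvature is determined by $S$, and we obtain
$$r\partial_rQ+Q=-2r^2S .$$
Thus $r(r^2-1)^2S$ is constant along rays. It vanishes at $r=1$, so $S=0$.

Since $\{r\ge1\}$ is simply connected, $\dot\gamma=\mathcal L_Y\gamma$ for some $Y$ smooth up to $r=1$. We have $\partial^2Y=O(r^{-2})$, so after subtracting a rotation, $\partial Y=O(r^{-1})$. By (6) and $\dot\lambda=0$, the function $\tilde f=\dot f-Yf$ satisfies $\nabla^2\tilde f=0$ and $x\cdot\nabla\tilde f=\tilde f$. It is therefore linear, and it is removed by adding a constant vector to $Y$. The even part is then $\mathcal L_Yg_m$.

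*Conclusion.* We have $h=\mathcal L_Yg_m$, with $Y$ bounded near the horizon and $Y=O(\log r)$ at infinity. Since $\beta h=0$, we have $\nabla^*\nabla Y=0$. The flat Laplacian of $Y$ is then $O(r^{-3}\log r)$, so $Y$ tends to a constant vector $b^0\partial_\tau+b^a\partial_a$. By (a), $Y=b^0\partial_\tau+b^a\nabla p_a$, and $h=2b^aH_a$. ∎

Let $Z_a$ be $H_a$ times a nonnegative radial cutoff supported in $m<r<2m$. By spherical symmetry we can normalize it so that $\int\langle Z_a,H_b\rangle=\delta_{ab}$. We write $Z_{ja}$, $H_{ja}$, $p_{ja}$ for these objects attached to $g_j$.

### 3.3. The ansatz

The $j$-th black hole has velocity $\omega J\xi_j=O(\varepsilon^{1/2})$. We adapt the time coordinate to its rest frame. Let
$$\vartheta(x)=\sum_j\chi_j\;\omega J\xi_j\cdot(x-\xi_j),$$
and let $\tilde\eta$ be the pull-back of $\eta_\omega$ by $(t,x)\mapsto(t+\vartheta(x),x)$. This flat metric is
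$$\tilde\eta=\eta_0+2(\omega Jx\cdot dx-d\vartheta)\,dt+\omega^2|x'|^2(dt+d\vartheta)^2+2\omega(Jx\cdot dx)\,d\vartheta-d\vartheta^2.\tag{7}$$
Where $\chi_j=1$ we have $\omega Jx\cdot dx-d\vartheta=\omega J(x-\xi_j)\cdot dx$. It follows that
$$\tilde\eta-\eta_0=O(\varepsilon+\omega\rho)\quad\text{on }M.\tag{8}$$
Define
$$\hat g=\eta_0+\sum_j\chi_j(g_j-\eta_0),\qquad\bar g=\hat g+\theta(\tilde\eta-\eta_0),\qquad w=2\theta\sum_j(1-\chi_j)U_j\,\mathsf e .$$
The static metric $\hat g$ serves for the linear theory, $\bar g$ fixes the gauge, and $\bar g+w$ is the approximate solution. All three equal $g_j$ for $|x-\xi_j|\le2m_j$. For $|x|\ge4\mu/\varepsilon$ we have $\bar g=\eta_\omega$.

We look for $g=\bar g+k$ with
$$\mathsf E[k]:=\mathrm{Ric}(\bar g+k)+\delta^*_{\bar g}\beta_{\bar g}k=0\ \text{ in }M,\qquad\mathsf Bk:=(\check k^{\,\top},\,L\beta_{\bar g}k)=0\ \text{ on }|x|=L .$$
Here the trace is reversed with $\bar g$, and $\top$ denotes restriction to the tangent spaces of the cylinder $\mathbb R\times\{|x|=L\}$.

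## 4. A linear theory

In this section we work in imaginary time with the Riemannian metric $\hat g$. Let $\mathsf L=\frac12\Delta_L$ and $\hat{\mathsf B}$ be the operators formed with $\hat g$. They do not mix even and odd parts, so we may take all tensors real.

The boundary operator satisfies the complementing condition of [ADN]. Indeed, consider an exponentially decaying harmonic solution in a half-space with normal $n$. The tangential components of $\check h$ vanish by the Dirichlet condition. Then $\beta h=0$ becomes a Neumann condition, first for the mixed components and next for $\check h_{nn}$, so these vanish too. The argument still applies if the tangential derivatives in $\beta h$ are multiplied by a number in $[0,1]$.

**Lemma 2.** *On the flat unit ball, a stationary solution of $\Delta h=0$, $\hat{\mathsf B}h=0$ is zero.*

*Proof.* The form $\beta h$ is harmonic and vanishes on the sphere, so $\mathrm{div}\,\check h=0$ in the ball. The component $\check h_{\tau\tau}$ vanishes by the Dirichlet condition.

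The vector $A_i=\check h_{\tau i}$ is harmonic, divergence-free and normal to the sphere. Integration by parts gives $\mathrm{curl}\,A=0$. So $A$ is the gradient of a harmonic function which is constant on the sphere, and $A=0$.

It remains to treat $S_{ij}=\check h_{ij}$. Let $a=S(n,n)$, and let $b$ be the tangential part of $S(n,\cdot)$. On the sphere, $S=a\,n\otimes n+n\otimes b+b\otimes n$, and $\mathrm{div}\,S=0$ gives
$$\partial_ra=-2a-\mathrm{div}_{S^2}b,\qquad\partial_rb=-3b .$$
Integrating by parts, we find
$$\int|\nabla S|^2=\oint(a\,\partial_ra+2b\cdot\partial_rb)=-\oint(2a^2+6|b|^2+a\,\mathrm{div}_{S^2}b),$$
$$\int\partial_kS_{ij}\,\partial_iS_{kj}=\oint(a\,\partial_ra+b\cdot\partial_rb+b\cdot\nabla a-2|b|^2)=-\oint(2a^2+5|b|^2+2a\,\mathrm{div}_{S^2}b).$$
Subtract the second line from twice the first. By the Cauchy–Schwarz inequality, $\int|\nabla S|^2\le-\oint(2a^2+7|b|^2)$. Hence $S=0$. ∎

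Let $\|T\|_{i,\nu}$ be the supremum over $x\in M$ of $\rho(x)^\nu$ times the scale-invariant $C^{i,1/2}$ norm of $T$ on a ball around $x$ whose radius is a small fixed multiple of $\rho(x)$. Near the horizons we use the charts (3). Put
$$\|h\|_*=\|h\|_{3,1/3},\qquad\|f\|_{**}=\|f\|_{1,7/3}.$$
For boundary data, $\|b\|_\partial$ is $L^{1/3}$ times the $C^{3,1/2}\times C^{2,1/2}$ norm of the components, as functions of $x/L$. Consider the projected problem
$$\mathsf Lh=f+\sum_{j,a}c_{ja}Z_{ja},\qquad\hat{\mathsf B}h=b,\qquad\int\langle h,Z_{ja}\rangle=0\quad\text{for all }j,a.\tag{9}$$

**Lemma 3.** *Assume (4). If $\varepsilon$ is small and $\varepsilon L$ is large, then (9) has a unique solution $(h,c)$, and*
$$\|h\|_*+|c|\le C(\|f\|_{**}+\|b\|_\partial).\tag{10}$$
*Moreover, every stationary 1-form $\alpha$ which vanishes on $|x|=L$ satisfies*
$$\|\alpha\|_{2,1/3}\le C\|\beta_{\hat g}\delta^*_{\hat g}\alpha\|_{0,7/3}.\tag{11}$$
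*The constant is independent of $\varepsilon$, $L$ and $\zeta$.*

*Proof.* Suppose that (10) fails along a sequence with $\varepsilon\to0$ and $\varepsilon L\to\infty$. Normalize $\|h\|_*+|c|=1$, so that the data tend to zero. We pass to subsequences freely.

Near $\xi_j$, the sequence converges to a solution $h^\infty=O(r^{-1/3})$ of $\frac12\Delta_Lh^\infty=\sum_ac^\infty_{ja}Z_{ja}$ on Schwarzschild space. Test against $H_{ja}$. The boundary terms are $O(r^{-4/3})$, so $c^\infty_{ja}=0$. Lemma 1 and the orthogonality conditions then give $h^\infty=0$.

Thus $c\to0$. By Schauder estimates, $\rho^{1/3}|h|$ stays bounded below at some points $x_n$. By the previous step, $\rho_n=\rho(x_n)\to\infty$. There are two cases.

If $\rho_n/L\to0$, rescale by $\rho_n$ about the nearest centre. The tensors $\rho_n^{1/3}h$ converge to a nonzero tensor with harmonic components on $\mathbb R^3$ minus a finite set $\Sigma$, bounded by $C\,\mathrm{dist}(\cdot,\Sigma)^{-1/3}$. The singularities are removable, and this contradicts Liouville's theorem.

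Otherwise, rescale by $L$. The tensors $L^{1/3}h$ converge to a nonzero solution of the problem of Lemma 2, with a removable singularity at the origin. This is again a contradiction, and (10) is proved.

The same argument proves (11). One uses Lemma 1(a) near the horizons, and uniqueness for the Dirichlet problem in the ball.

For existence, deform $\mathsf L$ to $\nabla^*\nabla+1$ and switch off the tangential derivatives in $\hat{\mathsf B}$. Schauder estimates hold along this path, so the operators are semi-Fredholm with constant index. At the end of the path we have a mixed Dirichlet–Neumann problem for $\check h$. It is uniquely solvable among stationary tensors, by the Lax–Milgram theorem and elliptic regularity. So the index is zero. Problem (9) adds $3N$ unknowns and $3N$ conditions, and it is injective by (10). It is therefore solvable. ∎

## 5. The projected nonlinear problem

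We now solve
$$\mathsf E[w+h]=\sum_{j,a}c_{ja}Z_{ja},\qquad\mathsf B(w+h)=0,\qquad\int\langle h,Z_{ja}\rangle=0.\tag{12}$$
The error of the ansatz satisfies
$$\mathsf E[w]=O\big(\rho^{-3}(\varepsilon+\omega\rho)\big).\tag{13}$$
To see this, note first that $\mathsf E[w]$ vanishes near the horizons and is $O(\varepsilon)$ where $0<\theta<1$. Where $\theta=1$ we use the following consequence of Taylor's formula. If $a=O(\varphi_1)$ and $b=O(\varphi_2)$, and the metrics involved are uniformly bounded and non-degenerate, then
$$\mathrm{Ric}(\eta_0+a+b)-\mathrm{Ric}(\eta_0+a)-\mathrm{Ric}(\eta_0+b)=O(\rho^{-2}\varphi_1\varphi_2).$$

On the support of $\chi_j$, the tensor $\bar g+w-\eta_0$ is the sum of
$$g_j-\eta_0,\qquad\tilde\eta-\eta_0,\qquad2(U-U_j)\mathsf e+(1-\chi_j)\,O(\varepsilon^2).$$
Their sizes are $\rho^{-1}$, $\varepsilon+\omega\rho$ and $\varepsilon$. Added separately to $\eta_0$, the first two give Ricci-flat metrics, and the third gives Ricci curvature $O(\varepsilon^4)$ by (5). Outside the supports of the $\chi_j$, the pieces are $\tilde\eta-\eta_0$ and $2U\mathsf e$, and the latter contributes $O(\rho^{-4})=O(\varepsilon\rho^{-3})$. Finally, by (5) the gauge term is
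$$O\big(\rho^{-2}\min(\varepsilon,\rho^{-1})\,(\rho^{-1}+\varepsilon+\omega\rho)\big).$$
This proves (13). Since $\omega\rho^{1/3}\le C\varepsilon$ on $M$, we conclude that
$$\|\mathsf E[w]\|_{**}\le C\varepsilon,\qquad\|\mathsf Bw\|_\partial\le CL^{-2/3}=Cr_0^{-2/3}\varepsilon.\tag{14}$$

**Lemma 4.** *One can fix $r_0>0$ so that, for all small $\omega$ and all $\zeta$ satisfying (4), Problem (12) has a smooth solution with $\|h\|_*\le C\varepsilon$, which depends continuously on $\zeta$. The metric $g=\bar g+w+h$ and the form $\alpha=\beta_{\bar g}(w+h)$ satisfy*
$$g-\tilde\eta=O(\rho^{-1}),\qquad\|\alpha\|_{2,1/3}\le C|c|.\tag{15}$$
*Moreover $c_{j3}=0$ for all $j$. If $\zeta\in\mathcal C_\Gamma$, then $g$ is invariant under the maps*
$$(t,x',x^3)\mapsto((\det\gamma)\,t,\ \gamma x',\ x^3),\qquad\gamma\in\Gamma.\tag{16}$$

*Proof.* Write (12) in the form (9), with
$$f=\mathsf Lh-\mathsf E[w+h],\qquad b=\hat{\mathsf B}h-\mathsf B(w+h).$$
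By (8), both $\bar g$ and $\bar g+w$ differ from $\hat g$ by $O(\varepsilon+r_0)$. Hence on the ball $\|h\|_*\le\delta$, the map $h\mapsto(f,b)$ has Lipschitz constant at most $C(\varepsilon+r_0+\delta)$, with $C$ independent of $r_0$. Fix $r_0$ and $\delta$ small. By (10) and (14), the contraction principle gives a solution with $\|h\|_*\le C\varepsilon$. From now on, constants may depend on $r_0$.

The iteration preserves reality in the variable $t$, and $g$ is Lorentzian off the horizons because it is close to $\hat g$. Ellipticity and the complementing condition are open conditions, so $h$ is smooth. For fixed $\omega$, identify nearby domains by diffeomorphisms which are translations near the horizons. The contraction then depends continuously on $\zeta$, and so does its fixed point.

The first estimate in (15) holds because $\varepsilon\rho^{-1/3}\le C\rho^{-1}$ on $M$. For the second, apply $\beta_g$ to (12). By (2),
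$$\beta_g\delta^*_{\bar g}\alpha=\sum c_{ja}\,\beta_gZ_{ja},\qquad\alpha=0\ \text{ on }|x|=L .$$
The operator on the left is as close to $\beta_{\hat g}\delta^*_{\hat g}$ as we wish if $r_0$, and then $\omega$, are small. So (11) applies.

Every step of the iteration commutes with $x^3\mapsto-x^3$, which gives $c_{j3}=0$. If $\zeta\in\mathcal C_\Gamma$, every step also commutes with (16), because $J\gamma=(\det\gamma)\,\gamma J$. ∎

## 6. The finite dimensional reduction

Let $B_j$ be the ball $|x-\xi_j|\le1/(\mu\varepsilon)$. For $a=1,2$, with $e_a$ the standard basis vectors, define
$$X_{ja}=\partial_a+\omega\,Je_a\cdot(x-\xi_j)\,\partial_t .$$
The second term cancels the contribution of order $\omega$ to the Lie derivative of (7) along $\partial_a$. On $B_j$ we thus have
$$\mathcal L_{X_{ja}}\tilde\eta=O(\varepsilon^2),\qquad\tfrac12(\mathcal L_{X_{ja}}\tilde\eta)_{tt}=\omega^2x^a .\tag{17}$$
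For the metric $g$ of Lemma 4, let $F_{ja}(\zeta)$ be the flux of the vector field $G(g)(X_{ja},\cdot)^\sharp$ through $\partial B_j$. It is continuous in $\zeta$.

**Lemma 5.** *Uniformly under (4),*
$$F_{ja}(\zeta)=8\pi\varepsilon^2\Big(\frac{\partial\mathcal V_m}{\partial\zeta_j^a}(\zeta)+O(\varepsilon^{1/3})\Big).$$

*Proof.* Near $\partial B_j$ we have $g=\tilde\eta+b$ with $b=2U\mathsf e+O(\varepsilon^{4/3})$, and each derivative gains a factor $\varepsilon$. Expanding at the flat metric $\tilde\eta$,
$$G(g)=G'_{\tilde\eta}(b)+G^{(2)}_{\tilde\eta}(b)+O(\varepsilon^5),$$
where $G^{(2)}$ is the quadratic term. By (5) and (8), $G(g)=O(\varepsilon^{10/3})$. The sphere has area $O(\varepsilon^{-2})$. So, with an error $O(\varepsilon^{7/3})$, we may use $\tilde\eta$ to raise the index and to define the flux.

*The linear term.* Let $\tilde U$ be obtained from $U$ by smoothing $U_j$ radially inside $B_j$, at scale $1/\varepsilon$. Extend $b$ to $B_j$ as $\tilde b=2\tilde U\mathsf e+O(\varepsilon^{4/3})$, with each derivative again gaining $\varepsilon$. Since $\tilde\eta$ is flat, $G'_{\tilde\eta}(\tilde b)$ is divergence-free. By (5), it equals $-2\Delta\tilde U\,dt^2+O(\varepsilon^{10/3})$. By (17), its contribution to the flux is
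$$\int_{B_j}\big\langle G'_{\tilde\eta}(\tilde b),\tfrac12\mathcal L_{X_{ja}}\tilde\eta\big\rangle=-2\int_{B_j}\Delta\tilde U\;\omega^2x^a\,dx+O(\varepsilon^{7/3}).$$

*The quadratic term.* With the same error we may replace $\tilde\eta$, $b$, $X_{ja}$ by $\eta_0$, $2U\mathsf e$, $\partial_a$. The metric
$$-e^{-2U}dt^2+e^{2U}|dx|^2=\eta_0+2U\mathsf e+2U^2\eta_0+O(U^3)$$
has $G_{ik}=-2\,\partial_iU\,\partial_kU+|\nabla U|^2\delta_{ik}$. This expression is therefore the spatial part of $G^{(2)}_{\eta_0}(2U\mathsf e)+G'_{\eta_0}(2U^2\eta_0)$. The last tensor has no flux against $\partial_a$, because $G'_{\eta_0}(2\tilde U^2\eta_0)$ is a divergence-free extension of it. So the quadratic term contributes
$$\oint_{\partial B_j}\big(-2\,\partial_aU\,\partial_nU+|\nabla U|^2n_a\big)\,dS=-2\int_{B_j}\Delta\tilde U\,\partial_a\tilde U\,dx .$$

In $B_j$, the function $-2\Delta\tilde U$ is radial about $\xi_j$ and has integral $8\pi m_j$. The self-interaction vanishes by symmetry. The mean value property gives
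$$F_{ja}=8\pi m_j\big(\omega^2\xi_j^a+\partial_a(U-U_j)(\xi_j)\big)+O(\varepsilon^{7/3}),$$
which is the assertion. ∎

**Lemma 6.** *For small $\omega$, if $F_{ja}(\zeta)=0$ for all $j$ and $a=1,2$, then $c=0$, $\alpha=0$ and $\mathrm{Ric}(g)=0$ in $M$.*

*Proof.* By (12) and (15), it suffices to show that $c=0$. Suppose that $c\ne0$ along a sequence $\omega\to0$. The divergence-free tensor $G(g)$ is the trace reverse of $\sum c_{ja}Z_{ja}-\delta^*_{\bar g}\alpha$. Hence $|G(g)|\le C|c|\rho^{-4/3}$.

Fix $j$, $a\in\{1,2\}$ and a large number $r_*$. On $B_j\cap\{\rho\ge r_*\}$ we have $\mathcal L_{X_{ja}}g=O(\rho^{-2})$, by (15) and (17). Since $F_{ja}=0$, the divergence theorem bounds the corresponding flux through $|x-\xi_j|=r_*$ by
$$C|c|\int_{r_*}^\infty r^{-4/3}\,dr\le C|c|\,r_*^{-1/3}.$$

Along a subsequence, $c/|c|\to c^\infty$, and $\alpha/|c|\to\alpha^\infty=O(r^{-1/3})$ in $C^2_{\rm loc}$ on the $j$-th Schwarzschild space. Let $G^\infty$ be the limit of $G(g)/|c|$. Its flux against $\partial_a$ through $r=r_*$ is $O(r_*^{-1/3})$. The same holds against $\nabla p_{ja}=\partial_a+O(r^{-1})$.

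Since $H_{ja}$ is trace-free and divergence-free, this last flux equals
$$\int_{r<r_*}\langle G^\infty,H_{ja}\rangle=c^\infty_{ja}-\oint_{r=r_*}H_{ja}(n,\alpha^\infty)=c^\infty_{ja}+O(r_*^{-1/3}).$$
Letting $r_*\to\infty$ gives $c^\infty_{ja}=0$ for $a=1,2$. As $c_{j3}=0$, this contradicts $|c^\infty|=1$. ∎

## 7. Crossing the light cylinder

Assume from now on that $F(\zeta)=0$. Multiply the coordinates by $\omega$ and the metric by $\omega^2$, which leaves the components unchanged. Set
$$y=\omega x,\qquad r=|y|,\qquad n=y/r,\qquad s=\log(r/r_0).$$
Pass to the inertial coordinates of the flat metric $\eta$ which agree with the rotating ones at time $0$. A $K$-invariant tensor is determined by its inertial components at time $0$. On these components, the inertial time derivative acts as $D=-\mathcal L_{Jy}$.

Let $u(y)$ be the components of $k=w+h$, and write $\partial=(D,\nabla)$. For $5\mu\varepsilon^{1/2}\le r\le r_0$, the equation $\mathsf E[k]=0$ reads
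$$(\Delta-D^2)u=\mathsf N[u]:=\mathcal A(u)*\partial^2u+\mathcal B(u)*\partial u*\partial u ,\tag{18}$$
and $\mathsf Bu=0$ at $r=r_0$. Here $*$ denotes contractions, $\mathcal A$ and $\mathcal B$ are polynomials in $(\eta+u)^{-1}$, and $\mathcal A(0)=0$. By (15) and Schauder estimates, for every fixed $r_1>0$ and every $i$,
$$\|u\|_{C^i(r_1\le r\le r_0)}\le C(r_1,i)\,\omega .\tag{19}$$

The group $SO(3)$ acts on tensor fields by rotating both $y$ and the spatial indices. Write $f=\sum_{l\ge0}f_l$ for the decomposition into isotypic components, and call $l$ the *type*. The projections are orthogonal for rotation-invariant Sobolev norms. We use three facts, for tensors of bounded rank.

1. The operators $\nabla$, $D$ and $\mathsf B$ preserve types, as do contractions and multiplication by $n$ or $\eta$. Indeed $D$ is a generator of the action, $\mathsf B$ is built from $D$ and equivariant operators, and the others are equivariant.
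2. On type $l$, both $D$ and the angular gradient have norm at most $C(1+l)$, and $(1+l)\|f_l\|_{H^i}\le C\|f_l\|_{H^{i+1}}$. Indeed, for rank $q$ the components of $f_l$ are sums of spherical harmonics of degrees between $l-q$ and $l+q$.
3. A product of tensors of types $l\le l'$ contains only types $l''$ with $|l''-l'|\le l$.

**Lemma 7.** *For every $\sigma_0>0$ there is $C$ such that, for small $\omega$, the Cauchy data at $r=r_0$ satisfy*
$$\sum_l(1+l)^3e^{\sigma_0l}\big(\|u_l\|_{H^3(S^2)}+\|\partial_su_l\|_{H^2(S^2)}\big)\le C\omega .$$

*Proof.* On the half-cylinder $\mathcal Z=(-\infty,0]\times S^2$, the operator
$$P=r^2(\Delta-D^2)=\partial_s^2+\partial_s+\Delta_{S^2}-r^2D^2$$
is uniformly elliptic and $\mathsf B$ is complementing, because $r_0$ is small. By [ADN], every $v$ with bounded support and $\mathsf Bv=0$ satisfies
$$\|v\|_{H^4(\mathcal Z)}\le C_0\big(\|Pv\|_{H^2(\mathcal Z)}+\|v\|_{L^2(\mathcal Z)}\big).\tag{20}$$

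Choose a smooth function $\sigma(s)\ge0$ which equals $\sigma_0$ near $s=0$ and vanishes for $s\le-s_1$. By taking $s_1$ large, we make its derivatives of orders 1 to 4 smaller than a number $\delta$, to be fixed in terms of $C_0$.

Let $v$ be $u$ times a cutoff in $s$ which equals $1$ for $s\ge-s_1$ and $0$ for $s\le-s_1-1$. Then $Pv=r^2\mathsf N[v]+f^0$, where $f^0$ is supported in $\{\sigma=0\}$. By (19), $v$ and $f^0$ are $O(\omega)$ in every Sobolev norm.

For $\kappa\in[0,1]$ and an integer $p$, define
$$E_l(s)=e^{\kappa\sigma(s)\min(l,p)},\qquad[f]_i=\sum_l(1+l)^3\|E_lf_l\|_{H^i(\mathcal Z)} .$$
The constants below do not depend on $\kappa$ or $p$.

For $l,l',l''$ as in fact 3, we have $E_{l''}=E_lE_{l'}e^{-\kappa\sigma q}$ with $0\le q\le2l$. The last factor has $C^2$ norm at most $C(1+l)^2$. There are at most $2l+1$ values of $l''$, and $1+l''\le2(1+l')$. Since $H^2(\mathcal Z)$ is an algebra, it follows that
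$$[f*f']_2\le C[f]_2[f']_2 .$$
By facts 1 and 2, $[r^i\partial^iv]_2\le C[v]_4$ for $i\le2$. Expanding $(\eta+v)^{-1}$ in a Neumann series, we obtain $[r^2\mathsf N[v]]_2\le C[v]_4^2$ whenever $[v]_4\le\delta_1$, for some fixed $\delta_1>0$.

Next, $\mathsf B(E_lv_l)=0$ because $E_l$ is constant near $s=0$. By fact 2,
$$\|P(E_lv_l)-E_lPv_l\|_{H^2}\le C\delta\|E_lv_l\|_{H^4},$$
with $C$ independent of $\sigma_0$. Apply (20) to $E_lv_l$. This commutator is absorbed if $\delta$ is small. By fact 2, the $L^2$ term is absorbed for $l$ larger than some fixed $l_0$. The types $l\le l_0$ contribute $O(\omega)$ by (19). Summing over $l$,
$$[v]_4\le C\omega+C[v]_4^2\qquad\text{whenever }[v]_4\le\delta_1 .$$

For fixed $p$, the quantity $[v]_4$ is finite and continuous in $\kappa$, and it is $O(\omega)$ at $\kappa=0$. For small $\omega$ it therefore remains $O(\omega)$ up to $\kappa=1$, uniformly in $p$. Let $p\to\infty$ and take traces at $s=0$. ∎

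**Lemma 8.** *Given $R>1$, for small $\omega$ the tensor $u$ extends smoothly to $r_0\le r\le R$. There it is $O(\omega)$ in every $C^i$ norm, and the associated $K$-invariant metric $\eta+u$ solves (1).*

*Proof.* Let $\Lambda$ multiply type $l$ by $1+l$. For tensor fields on $S^2$ and $\sigma\ge0$, set
$$|f|_\sigma=\sum_l(1+l)^3e^{\sigma(1+l)}\|f_l\|_{H^2(S^2)} .$$
As above, $|f*f'|_\sigma\le C|f|_\sigma|f'|_\sigma$. This constant does not depend on $\sigma$, and neither do the bounds which follow from facts 1 and 2.

Let $s$ range over the complex disc $|s|<S:=1+\log(R/r_0)$, and put $W=(\Lambda u,\partial_su)$. Then
$$|u|_\sigma+|r\partial u|_\sigma\le C|W|_\sigma,\qquad|r^2\partial^2u-n\otimes n\otimes\partial_s^2u|_\sigma\le C|\Lambda W|_\sigma ,$$
and the tensors on the left are linear in $W$. For small $|W|_\sigma$ we can solve (18) for $\partial_s^2u$ by a Neumann series. This gives a system $\partial_sW=\mathcal F(s,W)$, holomorphic in its arguments, with $\mathcal F(s,0)=0$ and
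$$|\mathcal F(s,W)-\mathcal F(s,W')|_\sigma\le C_1\big(|\Lambda(W-W')|_\sigma+|\Lambda W'|_\sigma|W-W'|_\sigma\big)\tag{21}$$
for $|W|_\sigma,|W'|_\sigma\le\delta_0\le1$. The constants $C_1$ and $\delta_0$ depend on $R$ and $r_0$, but not on $\sigma$.

Set $\lambda=8C_1$ and $\sigma(\varrho)=1+\lambda(S-\varrho)$. On functions $W(s)$ whose components $W_l$ are holomorphic in the disc, use the complete norm
$$\|W\|=\sup_{|z|=1}\Big(\sup_{0\le\varrho<S}|W(\varrho z)|_{\sigma(\varrho)}+\lambda\int_0^S|\Lambda W(\varrho z)|_{\sigma(\varrho)}\,d\varrho\Big).$$
We have
$$\lambda\int_{\varrho'}^S(1+l)e^{\sigma(\varrho)(1+l)}d\varrho\le e^{\sigma(\varrho')(1+l)} .$$
Hence a function $W_0$ independent of $s$ has norm at most $2|W_0|_{\sigma(0)}$, and
$$\Big\|\int_0^sf\Big\|\le2\sup_{|z|=1}\int_0^S|f(\varrho z)|_{\sigma(\varrho)}\,d\varrho .$$
By (21), the map $W\mapsto W_0+\int_0^s\mathcal F(\cdot,W)$ has Lipschitz constant at most $4C_1/\lambda=\frac12$ on the ball $\|W\|\le\delta_0$.

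Take for $W_0$ the Cauchy data of $u$ at $r=r_0$. Lemma 7, with $\sigma_0=\sigma(0)$, gives $|W_0|_{\sigma(0)}\le C\omega$. For small $\omega$ there is thus a fixed point with $\|W\|\le C\omega$. It yields a solution of (18) which is real for real $s$, analytic in $s$, and $O(\omega)$ in every $C^i$ norm on $r_0\le r\le R$.

This solution and the original one have the same Cauchy data, and (18) is non-characteristic at $r=r_0$. So they agree to infinite order there and join smoothly. In particular the Ricci tensor of the extension vanishes to infinite order at $s=0$. It is analytic in $s$, so it vanishes identically. ∎

## 8. Proofs of Theorems 1–3

By Appendix A, Theorems 1 and 2 are cases of Theorem 3, which we now prove.

### 8.1. The choice of the points

Fix $\mu$ so that (4) holds near $\bar\zeta$. For $\zeta\in\mathcal C_\Gamma$, the gradient $\nabla\mathcal V_m(\zeta)$ lies in $\mathcal C_\Gamma$. So does $F(\zeta)$, because (16) preserves $g$ and acts on the fields $X_{ja}$ as $\gamma$ acts on the indices. Let $A$ be the Hessian at $\bar\zeta$ of the restriction of $\mathcal V_m$. By Lemma 5, the continuous map
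$$\zeta\mapsto\zeta-(8\pi\varepsilon^2)^{-1}A^{-1}F(\zeta)$$
sends the ball $\{\zeta\in\mathcal C_\Gamma:|\zeta-\bar\zeta|\le C\varepsilon^{1/3}\}$ into itself, for $C$ large and $\omega$ small. Brouwer's theorem gives a zero $\zeta^\omega$ of $F$.

Lemmas 6 and 8 now give a solution of (1) on $\mathbb R\times\Omega$. We take $t+\vartheta(x)$ as the new time coordinate. This preserves $K$ and turns $\tilde\eta$ into $\eta_\omega$. The estimate in (iii) follows from (15) and Lemma 8. The convergence in (ii) follows from $\|h\|_*\le C\varepsilon$ and $d\vartheta=O(\varepsilon^{1/2})$.

In $M$, off the horizons, $K$ is timelike because $g$ is close to $\hat g$. For $r_0\le|y|\le R$ we have $g(K,K)=-1+|y'|^2+O(\omega)$ in $C^1$. This proves the rest of (iii).

### 8.2. The horizons

Near the $j$-th horizon, in the chart (3), $g$ solves the elliptic system
$$\mathrm{Ric}(g)+\delta^*_{g_j}\beta_{g_j}(g-g_j)=0 .$$
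Smooth solutions of analytic elliptic systems are analytic [Mo]. Hence $g$ extends holomorphically to complex $(a^1,a^2)$ near $0$.

Restrict it to $(a^1,a^2)=(X,iT)$ with $X,T$ real. The result is analytic, non-degenerate, Ricci-flat and invariant under
$$K=(4m_j)^{-1}(X\partial_T+T\partial_X).$$
In the wedge $X>|T|$ it coincides with our Lorentzian metric, since both are $K$-invariant and they agree at $T=0$. By analyticity it is real and Lorentzian near $X=T=0$. The flow of $K$ extends it to a neighbourhood of $\{X=\pm T\}$. The field $K$ vanishes on the sphere $X=T=0$ and acts on its normal planes as a boost of rate $1/(4m_j)$. This proves (ii).

### 8.3. The Killing fields

Let $Y$ be a Killing field commuting with $K$. Where $K$ is timelike, $Y$ projects to a Killing field $Y'$ of the metric on the space of orbits, and $Y'$ annihilates $g(K,K)$. Work in the variable $z=\varepsilon x$, on a fixed ball away from the points $(\bar\zeta_j,0)$. There the rescaled orbit metric tends to the Euclidean one in $C^3$, and
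$$\frac{1+g(K,K)}{2\varepsilon}\longrightarrow\Phi(z)=\sum_j\frac{m_j}{|z-(\bar\zeta_j,0)|}+\frac12|z'|^2\quad\text{in }C^1 .$$

Suppose that $Y'\neq0$ on this ball along a sequence $\omega\to0$, and normalize its 1-jet at the centre. A subsequence converges to a nonzero Euclidean Killing field which annihilates $\Phi$ on the ball, hence everywhere by analyticity. This field must vanish at each pole of $\Phi$. As $N\ge2$, it is a rotation about a horizontal line containing all the poles. Such a rotation preserves the sum in $\Phi$ but not $|z'|^2$, which is a contradiction.

Thus $Y=\varphi K$ on an open set, and Killing's equation makes $\varphi$ constant. A Killing field on a connected manifold is determined by its restriction to an open set. This proves (i) and completes the proof. ∎

## Appendix A. Facts on symmetric relative equilibria

Let $\Gamma$ be generated by the reflection in the $x^1$-axis, acting trivially on the indices. Then $\mathcal C_\Gamma$ consists of the configurations on that axis. On the convex set $\zeta_1^1<\dots<\zeta_N^1$, the function $\mathcal V_m$ has a positive definite Hessian, and it tends to $+\infty$ at the boundary and at infinity. It therefore has a unique critical point there, which is non-degenerate. This is Moulton's theorem [Mou].

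For equal masses, let $\Gamma$ be the dihedral group of the regular $N$-gon. Then $\mathcal C_\Gamma$ is a line parametrized by the radius $r$. On it, $\mathcal V_m=a/|r|+br^2$ with $a,b>0$, and the critical points are non-degenerate.

Finally, suppose that a relative equilibrium $\bar\zeta$ is symmetric under a reflection, and that the kernel of its Hessian is spanned by the infinitesimal rotation. That vector is odd under the reflection, so it does not belong to $\mathcal C_\Gamma$. Since the Hessian preserves $\mathcal C_\Gamma$, Theorem 3 applies.

## References

[A+] Z. Andrade et al., Periodic standing-wave approximation: overview and three-dimensional scalar models, Phys. Rev. D 70 (2004).

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, Comm. Pure Appl. Math. 17 (1964).

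[An] M. Anderson, On boundary value problems for Einstein metrics, Geom. Topol. 12 (2008).

[AS] S. Alexakis, V. Schlue, Non-existence of time-periodic vacuum space-times, J. Differential Geom. 108 (2018).

[BD] J. K. Blackburn, S. Detweiler, Close black-hole binary systems, Phys. Rev. D 46 (1992).

[BHS] R. Beig, J. M. Heinzle, B. Schmidt, Helically symmetric $N$-particle solutions in scalar gravity, Phys. Rev. Lett. 98 (2007).

[BM] G. Bunting, A. K. M. Masood-ul-Alam, Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time, Gen. Relativ. Gravit. 19 (1987).

[Ca] R. Caflisch, A simplified version of the abstract Cauchy–Kowalewski theorem with weak singularities, Bull. Amer. Math. Soc. 23 (1990).

[CDD] J. Campos, M. del Pino, J. Dolbeault, Relative equilibria in continuous stellar dynamics, Comm. Math. Phys. 300 (2010).

[CT] J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, Comm. Math. Phys. 34 (1973).

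[DGSW] Ó. Dias, G. Gibbons, J. Santos, B. Way, Static black binaries in de Sitter space, Phys. Rev. Lett. 131 (2023).

[EIH] A. Einstein, L. Infeld, B. Hoffmann, The gravitational equations and the problem of motion, Ann. of Math. 39 (1938).

[FUS] J. Friedman, K. Uryū, M. Shibata, Thermodynamics of binary black holes and neutron stars, Phys. Rev. D 65 (2002).

[GGB] E. Gourgoulhon, P. Grandclément, S. Bonazzola, Binary black holes in circular orbits I, Phys. Rev. D 65 (2002).

[GH] G. Gibbons, S. Hawking, Action integrals and partition functions in quantum gravity, Phys. Rev. D 15 (1977).

[GS] G. Gibbons, J. Stewart, Absence of asymptotically flat solutions of Einstein's equations which are periodic and empty near infinity, in *Classical General Relativity*, Cambridge Univ. Press, 1984.

[Hi] P. Hintz, Gluing small black holes along timelike geodesics I–III, arXiv preprints.

[Kl] C. Klein, Binary black hole spacetimes with a helical Killing vector, Phys. Rev. D 70 (2004).

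[LR] P. G. LeFloch, L. Rozoy, Schwarzschild–de Sitter space is not rigid, arXiv:2611.31019.

[Mc] S. McCormick, Static systems with many black holes and positive cosmological constant, arXiv:2612.13691.

[Mo] C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, Amer. J. Math. 80 (1958).

[Mou] F. R. Moulton, The straight line solutions of the problem of $n$ bodies, Ann. of Math. 12 (1910).

[Ro] D. C. Robinson, A simple proof of the generalization of Israel's theorem, Gen. Relativ. Gravit. 8 (1977).

[Sc] A. Schild, Electromagnetic two-body problem, Phys. Rev. 131 (1963).

[To] C. Torre, The helically-reduced wave equation as a symmetric-positive system, J. Math. Phys. 44 (2003).
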